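\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\pl}{\partial}
\newcommand{\ol}{\overline}
\newcommand{\1}{\mathbf{1}}

\begin{document}

\title[Diffusion approximation in nonconvex domains]
{On the diffusion approximation with in-flow data in nonconvex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Diffusion approximation; kinetic boundary layer; Langevin equation; neutron transport; grazing set; extrapolation length}
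\subjclass[2020]{35B25, 35Q84, 35Q49, 60H10}

\begin{abstract}
We prove that the diffusion approximation of two stationary kinetic equations with in-flow data holds uniformly up to the boundary, grazing directions included, in every smooth bounded domain and with the optimal rate. One is the Kolmogorov equation of a Langevin particle with small mass and variable friction, and the other is the neutron transport equation. For data independent of the velocity we also justify the extrapolation length, with an error of second order. Earlier uniform expansions for neutron transport needed convexity or radial symmetry. For the Langevin equation the extrapolation length was known from one dimensional computations.
\end{abstract}

\maketitle

\section{Introduction}

\noindent This paper is about the diffusion approximation of kinetic equations in a bounded domain $\Om\subset\R^n$, with data prescribed for the particles that cross $\pl\Om$. The solution is expected to be close to the sum of the solution to an elliptic Dirichlet problem and a boundary layer. The question is whether such an approximation holds uniformly, up to the boundary and including the grazing directions, when $\Om$ is not convex. We answer it for the two standard linear models.
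\smallskip

The first model is a particle of mass $\ep^2$ which obeys the Langevin equation
\begin{equation}\label{langevin}
\ep^2\ddot X=b(X)-\lam(X)\dot X+\sigma(X)\dot W
\end{equation}
and is absorbed when it leaves $\Om$. If $Y=\ep\dot X$ and $a=\sigma\sigma^t$, the generator of $(X,Y)$ is
\[
L^\ep=\ep^{-2}L_0+\ep^{-1}L_1,\qquad
L_0=\tfrac12a_{ij}(x)\pl_{y_iy_j}-\lam(x)y\cdot D_y,\qquad
L_1=y\cdot D_x+b(x)\cdot D_y.
\]
The mean exit time and the exit law are obtained from the problem
\begin{equation}\label{P1}
-L^\ep u^\ep=f\ \text{ in }\ \Om\times\R^n,\qquad
u^\ep=g\ \text{ on }\ \pl_+:=\{(x,y):x\in\pl\Om,\ y\cdot\nu(x)\ge0\}.
\end{equation}
In the whole space it is known (see \cite{FH,HMVW,IST}) that the limit $\ep\to0$ is governed by
\[
Lu=\frac{a_{ij}}{2\lam}\Big(\frac{u_{x_i}}{\lam}\Big)_{x_j}+\frac{b\cdot Du}{\lam}.
\]

We show (see Theorem~\ref{thm1}) that $u^\ep=u_0+B+O(\ep)$ up to the boundary, where $-Lu_0=f$ and $B$ is the boundary layer of the half-space. If $g$ does not depend on $y$, then, away from $\pl\Om$,
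\[
u^\ep=u_0+\ep\big(u_1+\lam^{-1}y\cdot Du_0\big)+O(\ep^2).
\]
Here $\ep u_1$ is the first order effect of moving $\pl\Om$ outwards by the distance $\ell\ep$ in the Riemannian metric $2\lam^3a^{-1}$, and $\ell$ is a universal constant.
\smallskip

The absorbing wall for \eqref{langevin} was listed as an unsolved problem by Wang and Uhlenbeck \cite{WU}. On the half-line with constant coefficients it was analyzed by Beals and Protopopescu \cite{BP} and solved explicitly by Marshall and Watson \cite{MW}, who found $\ell=-\zeta(1/2)$; see also the matched asymptotics in \cite{HDL}. For fixed $\ep$ and bounded domains we refer to \cite{HJV,LRR}. For constant friction, Ramil \cite{R} identified the leading order limit of the absorbed process and of its quasi-stationary distribution. We know of no earlier proof of the boundary layer expansion, or of the correction $u_1$, in a domain with curved boundary.
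\smallskip

The second model is the neutron transport equation with mean free path $\ep$,
\begin{equation}\label{P2}
-\ep v\cdot Du^\ep+u^\ep-\ol{u^\ep}=\ep^2f\ \text{ in }\ \Om\times\Sp,\qquad
u^\ep=g\ \text{ for }\ x\in\pl\Om,\ v\cdot\nu(x)\ge0,
\end{equation}
where $\Sp$ is the unit sphere and the bar is the average over $\Sp$. The classical theory is due to Bensoussan, Lions and Papanicolaou \cite{BLP}; see also \cite{BSS}. Wu and Guo \cite{WG} discovered that its boundary layer is wrong in $L^\infty$, already in a disk. Uniform expansions with curvature dependent layers were then obtained for the disk \cite{WG}, the annulus \cite{WYG} and smooth convex domains \cite{W1,W2}. For general domains Guo and Wu \cite{GW} proved an $L^2$ estimate of order $\ep^{1/2}$, and they singled out nonconvexity as the obstacle to a uniform theory.
\smallskip

We prove (see Theorem~\ref{thm2}) a uniform expansion with error $O(\ep)$ in all smooth bounded domains and all dimensions. The layer is obtained by transporting the density of the flat half-space problem along the actual rays of $\Om$. In particular, the classical expansion of $\ol{u^\ep}$ is uniformly valid, although that of $u^\ep$ is not.
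\smallskip

The method comes from Ishii, Souganidis and Tran \cite{IST}. They treated the small mass limit in $\R^n$ by the maximum principle, using perturbed test functions (see Evans \cite{E}) with an added term that is coercive in the velocity. For a limit problem with degenerate friction they also used a barrier which is concave in a suitably reparametrized distance to the interface. We combine the two constructions and apply the concave function to the perturbed distance. The resulting barrier is bounded uniformly in $\ep$ and absorbs any error of order one that decays across the layer, whatever the sign of the curvature. What remains is the singularity of the layer at the grazing set. For \eqref{P1} we absorb it by adding a small multiple of the square of the layer to the test function. For \eqref{P2} we remove it by an integration by parts in the free flight.
\smallskip

Two other ideas are borrowed. The reduction of the extrapolation length to an overshoot follows the corrected diffusion approximations of Siegmund \cite{S} and Gobet and Menozzi \cite{GM}. The maximum principle for the integral equation of the density was used, for radiative transfer in convex domains, by Dematt\`e and Vel\'azquez \cite{DV}.

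\subsection*{Organization of the paper}
Section~2 lists the hypotheses, defines the boundary layers and states the theorems. The Langevin equation is treated in Section~3 and the transport equation in Section~4. Both rely on properties of half-space problems, which we prove in Section~5.

\subsection*{Terminology and Notation}
We write $\nu$ for the outward unit normal to $\Om$ and sum over repeated indices. Both problems are in backward form; the change $v\mapsto-v$ turns \eqref{P2} into the usual in-flow problem. The positive constants $C$ and $c$ do not depend on $\ep\in(0,1)$.
\smallskip

A \emph{weight} is a nondecreasing function $\om:[0,\infty)\to[1,\infty)$ such that $\log\om(r)=o(r^2)$ as $r\to\infty$. The letter $\om$ denotes weights which are independent of $\ep$ and may change from line to line. When no argument is shown, it is $|y|$. Polynomials, exponentials and products of weights are bounded by weights.

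\section{The assumptions and the results}

For both models we suppose that
\begin{equation}\label{A1}
\Om\ \text{is a bounded domain with $C^\infty$ boundary}\quad\text{and}\quad f\in C^\infty(\ol\Om).
\end{equation}
Nothing is assumed about the curvature of $\pl\Om$. Finitely many derivatives would be enough, but we do not count them.

\subsection*{The Langevin equation}
Let $n\ge1$. We assume that
\begin{equation}\label{A2}
\sigma,b,\lam\in C^\infty(\ol\Om),\qquad \lam>0\ \text{ and }\ a=\sigma\sigma^t>0\ \text{ on }\ \ol\Om,
\end{equation}
where $\lam$ is scalar, and that
\begin{equation}\label{A3}
g\in C^\infty(\ol\Om\times\R^n)\ \text{and all its derivatives grow at most polynomially in }y.
\end{equation}
If $(X,Y)$ starts at $(x,y)\in\Om\times\R^n$ and $\tau$ is the exit time of $X$ from $\Om$, the solution to \eqref{P1} is
\begin{equation}\label{rep}
u^\ep(x,y)=\E\Big[g(X_\tau,Y_\tau)+\int_0^\tau f(X_t)\,dt\Big].
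\end{equation}
By Lemma~\ref{comp} below this is well defined for small $\ep$, and it agrees with any classical solution that is bounded by a weight.
\smallskip

The method of characteristics gives $\delta>0$ and $d\in C^\infty(\ol\Om)$, which is positive in $\Om$ and zero on $\pl\Om$, such that
\begin{equation}\label{eik}
aDd\cdot Dd=2\lam^3\quad\text{in}\ \ N:=\{x\in\ol\Om:d(x)\le\delta\}.
\end{equation}
Near $\pl\Om$ this is the distance to the boundary in the metric $2\lam^3a^{-1}$. We set
\begin{equation}\label{var}
\Sigma=\frac a{2\lam},\qquad e=\frac{\Sigma^{1/2}Dd}{\lam},\qquad
z=\frac{d(x)}\ep,\qquad \eta=\Sigma^{-1/2}y,\qquad w=\eta\cdot e=\frac{y\cdot Dd}{\lam}.
\end{equation}
Then $|e|=1$ in $N$, and $\pl_+$ is the set where $z=0$ and $w\le0$.
\smallskip

To define the layer we regard $z$, $w$ and $\eta$ as independent variables. Let
\[
dZ=R\,dt,\qquad dR=-R\,dt+\sqrt2\,dW,\qquad (Z_0,R_0)=(z,w),
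\]
let $T=\inf\{t\ge0:Z_t\le0\}$, and let $\xi$ be an independent standard Gaussian vector in $\R^n$. For $x\in N$ we put
\begin{gather}
G(x,r,\eta)=g\big(x,\Sigma^{1/2}(\eta+(r-\eta\cdot e)e)\big),\notag\\
U(x,z,w,\eta)=\E\,G\big(x,R_T,e^{-T}\eta+\sqrt{1-e^{-2T}}\,\xi\big).\label{U}
\end{gather}

\begin{prop}\label{half1}
Assume \eqref{A1}, \eqref{A2} and \eqref{A3}. Then:

\emph{(i)} As $z\to\infty$, the law of $R_T$ converges in total variation to a probability measure $\pi$ on $(-\infty,0]$, which is independent of $w$ and has moments of all orders.

\emph{(ii)} $U$ is smooth for $z>0$ and continuous up to $\{z=0,\ w\le0\}$, where it equals $G(x,w,\eta)$. For $z>0$,
\begin{equation}\label{Ueq}
wU_z+U_{ww}-wU_w+\Delta_\eta U-\eta\cdot D_\eta U=0\quad\text{and}\quad e\cdot D_\eta U=0.
\end{equation}

\emph{(iii)} The function $g_\infty(x):=\int\E\,G(x,r,\xi)\,\pi(dr)$ is smooth in $N$, and
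\begin{equation}\label{Udecay}
|U-g_\infty|+|D_x(U-g_\infty)|+|D_\eta U|\le\om(|w|+|\eta|)\,e^{-z/4}.
\end{equation}
\end{prop}

The extrapolation length is $\ell:=-\int r\,\pi(dr)$. The function $z+w-\E R_T$ solves $wh_z+h_{ww}-wh_w=0$, vanishes for $z=0$ and $w\le0$, and behaves like $z+w+\ell$ at infinity. This is the problem for which $\ell=-\zeta(1/2)=1.4603\ldots$ was computed in \cite{MW}. We only quote this value, and no proof below uses it.
\smallskip

Fix a smooth cutoff $\chi$, supported in $\{d<\delta\}$ and equal to $1$ in $\{d\le\delta/2\}$. With $z,w,\eta$ as in \eqref{var}, the boundary layer of $g$ is
\[
B(x,y)=\chi(x)\big(U(x,z,w,\eta)-g_\infty(x)\big).
\]

\begin{thm}\label{thm1}
Assume \eqref{A1}, \eqref{A2} and \eqref{A3}, and let $u_0$ solve $-Lu_0=f$ in $\Om$ and $u_0=g_\infty$ on $\pl\Om$. For every $\theta>0$ there exist $C,\ep_0>0$ such that, for $\ep<\ep_0$, the following hold in $\Om\times\R^n$.

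\emph{(i)} $|u^\ep-u_0-B|\le C\ep\,e^{\theta|y|^2}$.

\emph{(ii)} If $g=g(x)$, then $g_\infty=g$ and
\[
\big|u^\ep-u_0-\ep\big(u_1+\lam^{-1}y\cdot Du_0+B_1\big)\big|\le C\ep^2e^{\theta|y|^2},
\]
where $B_1$ is the boundary layer of $g_1=-\lam^{-1}y\cdot Du_0$ and
\begin{equation}\label{u1}
Lu_1=0\ \text{ in }\ \Om,\qquad
u_1=-\ell\,\frac{a\nu\cdot Du_0}{(2\lam^3\,a\nu\cdot\nu)^{1/2}}\ \text{ on }\ \pl\Om.
\end{equation}
\end{thm}

With $f=0$, part (i) identifies the limit of the joint law of the exit point and the exit velocity. With $f=1$ and $g=0$, part (ii) is a two term expansion of the mean exit time.

\subsection*{Neutron transport}
Let $n\ge2$ and
\begin{equation}\label{A4}
g\in C^\infty(\pl\Om\times\Sp).
\end{equation}
For $x\in\Om$ and $v\in\Sp$, let $t=t(x,v)=\inf\{r>0:x+\ep rv\notin\Om\}$ and
\[
\cT[h,g](x,v)=e^{-t}g(x+\ep tv,v)+\int_0^te^{-r}h(x+\ep rv,v)\,dr.
\]
We write $\cM u=\ep v\cdot Du+\ol u-u$. A solution to $-\cM u=F$ with boundary data $g$ is a bounded Borel function such that $u=\cT[\ol u+F,g]$. Since $t\le\operatorname{diam}\Om/\ep$, the right hand side is a monotone strict contraction for the supremum norm. Hence the solution exists, is unique and is nondecreasing in $F$ and $g$. Functions in $C^1(\ol\Om\times\Sp)$ solve the problem with their own data.
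\smallskip

For this model $d\in C^\infty(\R^n)$ is a truncation of the signed Euclidean distance to $\pl\Om$. It is positive in $\Om$, negative outside $\ol\Om$ and equal to the signed distance in $\{|d|\le\delta\}$. Moreover $|Dd|\le1$, and all derivatives of $d$ are bounded. Again $z=d(x)/\ep$. We take $\delta$ so small that the nearest boundary point $\hat x$ depends smoothly on $x\in\{|d|\le\delta\}$, and we define $\chi$ as before with $|d|$ in place of $d$.
\smallskip

A free flight has the probability density $p(\xi)=|\Sp|^{-1}|\xi|^{1-n}e^{-|\xi|}$. At $x\in\pl\Om$ the density of the classical half-space problem solves, for $z>0$,
\begin{equation}\label{milne}
\rho(x,z)=\int_{\{\xi\cdot\nu<z\}}\rho(x,z-\xi\cdot\nu)\,p\,d\xi
+\int_{\{\xi\cdot\nu\ge z\}}g\Big(x,\frac\xi{|\xi|}\Big)\,p\,d\xi.
\end{equation}
The next result is classical (see \cite{BLP,BSS}). We include a short proof that covers all dimensions.

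\begin{prop}\label{half2}
Assume \eqref{A1} and \eqref{A4}. Then \eqref{milne} has a unique bounded solution. There exist $\al\in(0,1/4]$ and $g_\infty\in C^\infty(\pl\Om)$ such that
\[
|\rho-g_\infty|+|D_x(\rho-g_\infty)|\le Ce^{-\al z}.
\]
If $g=v\cdot q(x)$, then $g_\infty=\ell_n\,\nu\cdot q$, where $\ell_n>0$ depends only on $n$.
\end{prop}

The number $\ell_3=0.7104\ldots$ is Hopf's constant. For $x\in\R^n$ we let
\[
\varrho(x,r)=\chi(x)\big(\rho(\hat x,r)-g_\infty(\hat x)\big)\ \text{ if }\ r>0,\qquad \varrho(x,r)=0\ \text{ if }\ r\le0.
\]
The boundary layer of $g$ is
\[
B=\cT[\varrho^\ep,\,g-g_\infty],\quad\text{where}\quad\varrho^\ep(x)=\varrho(x,d(x)/\ep).
\]
Since $t\ge z$ and $|Dd|\le1$, we have $|B|\le Ce^{-\al z}$.

\begin{thm}\label{thm2}
Assume \eqref{A1} and \eqref{A4}. Let $u^\ep$ solve \eqref{P2}, and let $u_0$ solve $-\Delta u_0=nf$ in $\Om$ and $u_0=g_\infty$ on $\pl\Om$. There exist $C,\ep_0>0$ such that, for $\ep<\ep_0$, the following hold in $\Om\times\Sp$.

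\emph{(i)} $|u^\ep-u_0-B|+|\ol{u^\ep}-u_0-\varrho^\ep|\le C\ep$.

\emph{(ii)} If $g=g(x)$, then $g_\infty=g$ and
\[
|u^\ep-u_0-\ep(u_1+v\cdot Du_0+B_1)|\le C\ep^2,
\]
where $B_1$ is the boundary layer of $g_1=-v\cdot Du_0$, and $u_1$ is harmonic with $u_1=-\ell_n\,\nu\cdot Du_0$ on $\pl\Om$.
\end{thm}

In both theorems $B=0$ when $g=g(x)$. Thus part (ii), with $u_0$ not constant, shows that the rate in part (i) is optimal.

\section{The Langevin equation in a bounded domain}

In this section $\al=1/4$ and $\cL=\ep^2L^\ep=L_0+\ep L_1$. We write
\[
\Gamma(\phi,\psi)=\tfrac12aD_y\phi\cdot D_y\psi\quad\text{and}\quad\Gamma(\phi)=\Gamma(\phi,\phi),
\]
so that
\begin{equation}\label{rules}
\cL(\phi\psi)=\phi\cL\psi+\psi\cL\phi+2\Gamma(\phi,\psi),\qquad
\cL F(\phi)=F'(\phi)\cL\phi+F''(\phi)\Gamma(\phi).
\end{equation}

\subsection*{Formal expansion}
For $\phi\in C^\infty(\ol\Om)$ we look for $\phi^\ep=\phi+\ep\phi_1+\ep^2\phi_2+\ep^3\phi_3$ such that $L^\ep\phi^\ep$ is close to $L\phi$. As in \cite{IST}, we take
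\[
\phi_1=\frac{y\cdot D\phi}\lam\quad\text{and}\quad\phi_2=\frac{y_iy_j}{2\lam}\Big(\frac{\phi_{x_i}}\lam\Big)_{x_j},
\]
which give $L_0\phi_1+L_1\phi=0$ and $L_0\phi_2+L_1\phi_1=L\phi$. Next, $L_1\phi_2$ is an odd polynomial in $y$ of degree at most three. On such polynomials $L_0$ is triangular with eigenvalues $-\lam$ and $-3\lam$, so we may define $\phi_3$ by $L_0\phi_3=-L_1\phi_2$. Then $L^\ep\phi^\ep=L\phi+\ep^2L_1\phi_3$ and
\begin{equation}\label{ptf}
|L^\ep\phi^\ep-L\phi|\le C\ep^2(1+|y|^4),\qquad |\phi^\ep|\le C(1+|\ep y|^3).
\end{equation}

Near the boundary the natural variable is the perturbed distance
\[
s:=z+w=\ep^{-1}\big(d+\ep\lam^{-1}y\cdot Dd\big).
\]
We have $\cL z=\lam w$ and $L_0w=-\lam w$. Together with \eqref{eik} this gives
\begin{equation}\label{s}
\cL s=\ep L_1w,\qquad |L_1w|+|L_1\eta|\le C(1+|y|^2),\qquad
\Gamma(s)\le C,\qquad\Gamma(s)=\lam\ \text{ in }\ N.
\end{equation}

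In the variable $\eta$ we have $L_0=\lam(\Delta_\eta-\eta\cdot D_\eta)$ and $\Gamma(\phi)=\lam|D_\eta\phi|^2$. When $L_0$ is applied to $U(x,z,\eta\cdot e,\eta)$, the mixed derivative $e\cdot D_\eta U_w$ vanishes. The first equation in \eqref{Ueq} therefore cancels all terms of order one in $\cL B$, and we are left with
\begin{gather}
\cL B=\ep\big[y\cdot D_x\big(\chi(U-g_\infty)\big)+\chi\,L_1\eta\cdot D_\eta U+\chi\,(L_1w)\,U_w\big],\label{LB}\\
\Gamma(B)=\lam\chi^2\big(U_w^2+|D_\eta U|^2\big).\label{GB}
\end{gather}
In \eqref{LB}, $D_x$ acts with $z,w,\eta$ fixed. The last term of \eqref{LB} contains the curvature of $\pl\Om$. It is the one that needs care, because we have no bound on $U_w$ at the grazing set $z=w=0$.

\subsection*{The rigorous estimates}
The proof of Theorem~\ref{thm1} rests on two lemmas. The first is a comparison principle which allows errors of size $\ep^{-2}$ inside the layer.

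\begin{lem}\label{comp}
Let $\theta>0$ and a weight $\om$ be given. There exist $C,\ep_0>0$, independent of $f$ and $g$, with the following properties for $\ep<\ep_0$. The expectation \eqref{rep} is finite. If $\phi\in C^2(\Om\times\R^n)$ is continuous up to $\pl_+$, $|\phi|$ is bounded by some weight and, for some $\kappa\ge0$,
\[
L^\ep\phi\le-f+\kappa\om\,(1+\ep^{-2}e^{-\al z})\ \text{ in }\ \Om\times\R^n
\quad\text{and}\quad\phi\ge g-\kappa\om\ \text{ on }\ \pl_+,
\]
then $u^\ep\le\phi+C\kappa e^{\theta|y|^2}$.
\end{lem}

The second lemma disposes of $U_w$.

\begin{lem}\label{square}
The function $Q=e^{\al s}B^2$ satisfies, in $\Om\times\R^n$,
\[
0\le Q\le\om\quad\text{and}\quad\cL(\pm B-\ep Q)\le\ep\om e^{-\al z}.
\]
\end{lem}

We first deduce the theorem, and then return to the lemmas.

\begin{proof}[Proof of Theorem~\ref{thm1}]
Since $L$ is uniformly elliptic and has no zeroth order term, $u_0$ exists and belongs to $C^\infty(\ol\Om)$. Let $u_0^\ep$ be its perturbation as in \eqref{ptf}, and set
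\[
\phi_\pm=\pm(u_0^\ep+B)-\ep Q.
\]
By Proposition~\ref{half1}, these functions are smooth in $\Om\times\R^n$, continuous up to $\pl_+$ and bounded by a weight. On $\pl_+$ we have $B=g-u_0$, and hence $\phi_\pm\ge\pm g-\ep\om$. In the interior, \eqref{ptf} and Lemma~\ref{square} give
\[
L^\ep\phi_\pm\le\mp f+\ep\om\,(1+\ep^{-2}e^{-\al z}).
\]
Lemma~\ref{comp}, with $\kappa=\ep$ and the data $(\pm f,\pm g)$, yields $\pm u^\ep\le\phi_\pm+C\ep e^{\theta|y|^2}$. Since $Q\ge0$ and $|u_0^\ep-u_0|\le\ep\om$, this proves (i).
\smallskip

Now let $g=g(x)$. It is clear that $g_\infty=g$. Let $v^\ep$ be the solution with the data $(0,g_1)$, so that $u^\ep-\ep v^\ep$ is the solution with the data $(f,g-\ep g_1)$. We have
\[
|L^\ep u_0^\ep+f|\le\ep^2\om\ \text{ in }\ \Om\times\R^n\quad\text{and}\quad
|u_0^\ep-(g-\ep g_1)|\le\ep^2\om\ \text{ on }\ \pl_+.
\]
Lemma~\ref{comp}, with $\kappa=\ep^2$, gives $|u^\ep-\ep v^\ep-u_0^\ep|\le C\ep^2e^{\theta|y|^2}$.

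We apply (i) to $v^\ep$. If $G_1$ is the function $G$ associated with $g_1$, then
\[
\E\,G_1(x,r,\xi)=-r\,\lam^{-1}\Sigma^{1/2}e\cdot Du_0=-r\,\frac{aDd\cdot Du_0}{2\lam^3}.
\]
On $\pl\Om$, \eqref{eik} gives $Dd=-(2\lam^3/a\nu\cdot\nu)^{1/2}\nu$. Thus $(g_1)_\infty$ is the boundary value in \eqref{u1}, and $|v^\ep-u_1-B_1|\le C\ep e^{\theta|y|^2}$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{square}]
By \eqref{Udecay} we have $|B|\le\om e^{-\al z}$, which gives the bound on $Q$. From \eqref{Udecay}, \eqref{s}, \eqref{LB} and \eqref{GB},
\begin{equation}\label{LB2}
|\cL B|\le\ep\om\big(\Gamma(B)^{1/2}+e^{-\al z}\big).
\end{equation}
The rules \eqref{rules} give
\[
\cL Q=e^{\al s}\Big[2\Gamma(B)+2B\cL B+4\al B\,\Gamma(B,s)+\big(\al^2\Gamma(s)+\al\ep L_1w\big)B^2\Big].
\]
By \eqref{s} and \eqref{LB2}, the last three terms in the bracket are bounded in absolute value by
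\[
\om e^{-\al z}\Gamma(B)^{1/2}+\om e^{-2\al z}\le\Gamma(B)+\om e^{-2\al z}.
\]
Since $e^{\pm\al w}\le\om$, it follows that
\[
\cL Q\ge e^{\al s}\Gamma(B)-\om e^{-\al z}.
\]
On the other hand, \eqref{LB2} and Young's inequality give
\[
|\cL B|\le\ep\big(e^{\al s}\Gamma(B)+\om e^{-\al z}\big).
\]
The two inequalities imply the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{comp}]
It suffices to consider $\theta$ so small that $2\theta a\le\lam I$, and to prove the estimate with $2\theta$ in place of $\theta$. Let $\cE=e^{\theta|y|^2}$. Then
\[
\cL\cE=\big(\theta\operatorname{tr}a+2\theta^2ay\cdot y-2\theta\lam|y|^2+2\ep\theta\,b\cdot y\big)\cE\le(C-c|y|^2)\cE.
\]
Moreover $|\Gamma(\cE,s)|\le C|y|\cE$. Thus, for small $\ep$, \eqref{rules} and \eqref{s} give
\[
\cL(\cE e^{-\al s})\le(C-\tfrac c2|y|^2)\,\cE e^{-\al s}.
\]
Consequently there is $K_0>0$, independent of $\ep$, such that
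\begin{equation}\label{K0}
\cL\cE\le K_0-2\cE\quad\text{and}\quad\cL(\cE e^{-\al s})\le(K_0-2\cE)e^{-\al s}.
\end{equation}

We begin with the interior barrier. Let $\psi\in C^\infty(\ol\Om)$ solve $L\psi=-1$, and set
\[
\Psi_0=K_0\psi^\ep+\ep^2\cE+K_1.
\]
By \eqref{ptf} and \eqref{K0}, for small $\ep$,
\[
L^\ep\Psi_0\le C\ep^2(1+|y|^4)-2\cE\le-\cE.
\]
The term $\ep^2\cE$ is coercive, in the sense that $\ep^2\cE\ge\frac12\theta^2|\ep y|^4$. In view of the second bound in \eqref{ptf}, we can choose $K_1$ independent of $\ep$ so that $\frac12\ep^2\cE\le\Psi_0\le C\cE$.
\smallskip

Next we construct the barrier for the layer. Choose $K$ with $K\al^2\min\lam\ge K_0$, and set
\[
\Psi_1=(\cE-K)e^{-\al s}+K_2.
\]
Where $\cE\le2K$, the velocity is bounded, and so is $e^{-\al s}$, because $z\ge0$. Hence there is $K_2$ independent of $\ep$ such that $\frac12\cE e^{-\al s}\le\Psi_1\le C\cE^2$. We have
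\[
\cL e^{-\al s}=\big(\al^2\Gamma(s)-\al\ep L_1w\big)e^{-\al s}.
\]
Using \eqref{s} and \eqref{K0} we find, for small $\ep$,
\[
\cL\Psi_1\le\big(K_0\1_{\{d>\delta\}}-2\cE+K\al\ep|L_1w|\big)e^{-\al s}\le-\cE e^{-\al s}+K_3\ep^2\cE.
\]
In the last step we used that $e^{-\al s}\le e^{-\al\delta/\ep}e^{\al|w|}$ when $d>\delta$.
\smallskip

The function $\Psi=\Psi_1+(K_3+1)\Psi_0$ therefore satisfies
\begin{equation}\label{Psi}
L^\ep\Psi\le-\cE\,(1+\ep^{-2}e^{-\al s})\quad\text{and}\quad
\tfrac12\cE\,(e^{-\al s}+\ep^2)\le\Psi\le C\cE^2.
\end{equation}
Let $\tau_k$ be the minimum of $k$ and the exit time from $\{d>1/k,\ |y|<k\}$. Since $Y$ does not explode, $\tau_k$ increases to $\tau$. It\^o's formula and \eqref{Psi} give
\[
\E\,\Psi(X_{\tau_k},Y_{\tau_k})+\E\int_0^{\tau_k}\cE\,(1+\ep^{-2}e^{-\al s})\,dt\le C\cE(y)^2,
\]
where the integrand is evaluated along the process. In particular $\E\tau<\infty$ and, for fixed $\ep$, $\sup_k\E\,\cE(Y_{\tau_k})<\infty$.

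The exit point $(X_\tau,Y_\tau)$ belongs to $\pl_+$, where $s\le0$. Since $\om(1+e^{\al w})\le C\cE$, Fatou's lemma yields
\begin{equation}\label{green}
\E\,\om(|Y_\tau|)+\E\int_0^\tau\om\,(1+\ep^{-2}e^{-\al z})\,dt\le C\cE(y)^2.
\end{equation}
This holds for every weight, with $C$ depending on it, and so \eqref{rep} is finite.

Finally, we apply It\^o's formula to $\phi$ up to $\tau_k$. The variables $\phi(X_{\tau_k},Y_{\tau_k})$ are bounded in $L^2$ and converge to $\phi(X_\tau,Y_\tau)$. Letting $k\to\infty$ and using the hypotheses and \eqref{green}, we obtain $\phi\ge u^\ep-C\kappa\cE^2$.
\end{proof}

\section{Neutron transport}

Here $\al$ is the exponent of Proposition~\ref{half2}. The perturbation of $\phi\in C^\infty(\ol\Om)$ is now
\[
\phi^\ep=\sum_{k=0}^3\ep^k(v\cdot D)^k\phi,
\]
and it satisfies
\begin{equation}\label{ptf2}
\cM\phi^\ep=n^{-1}\ep^2\Delta\phi+\ep^4(v\cdot D)^4\phi.
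\end{equation}
Again there are two lemmas. The first is the counterpart of Lemma~\ref{comp}.

\begin{lem}\label{stab}
There exist $C,\ep_0>0$ such that, if $\ep<\ep_0$, $|F|\le\ep^2+e^{-\al z}$ and $|g|\le1$, then the solution to $-\cM u=F$ with boundary data $g$ satisfies $|u|\le C$.
\end{lem}

The second says that, after averaging in $v$, the curvature produces only an error of order $\ep$.

\begin{lem}\label{cons}
In $\Om$ we have $|\ol B-\varrho^\ep|\le C\ep\,(\ep^2+e^{-\al z})$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm2}]
By its definition, $B$ solves $-\cM B=\varrho^\ep-\ol B$ with boundary data $g-g_\infty$. In view of \eqref{ptf2} and Lemma~\ref{cons}, the function $u^\ep-u_0^\ep-B$ solves a problem whose source is bounded by $C\ep(\ep^2+e^{-\al z})$ and whose boundary data are bounded by $C\ep$. Lemma~\ref{stab} gives $|u^\ep-u_0-B|\le C\ep$. We average in $v$ and use Lemma~\ref{cons} once more to complete the proof of (i).
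\smallskip

If $g=g(x)$, then $\rho=g_\infty=g$. Let $v^\ep$ be the solution with the data $(0,g_1)$. The function $u^\ep-\ep v^\ep-u_0^\ep$ has a source of order $\ep^4$ and boundary data of order $\ep^2$. By Lemma~\ref{stab} it is bounded by $C\ep^2$. Part (i) and the last claim of Proposition~\ref{half2} give $|v^\ep-u_1-B_1|\le C\ep$, and (ii) follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{stab}]
For $\psi=K-|x|^2$ with $K$ large, we have $1\le\psi^\ep\le C$ and $\cM\psi^\ep=-2\ep^2$. Let
\[
q=(1+\al\,v\cdot Dd)^{-1}\quad\text{and}\quad\Psi_1=2-qe^{-\al z},
\]
so that $0\le\Psi_1\le2$. We compute
\[
\cM\Psi_1=-e^{-\al z}\big(\ol q-1+\ep\,v\cdot Dq\big).
\]
By the symmetry $v\mapsto-v$, the average $\ol q$ equals that of $(1-\al^2(v\cdot Dd)^2)^{-1}$. Hence $\ol q\ge1+\al^2|Dd|^2/n$. Now $|Dd|=1$ if $d\le\delta$, and $e^{-\al z}\le C\ep^2$ otherwise. Thus, for small $\ep$,
\[
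\cM\Psi_1\le-ce^{-\al z}+C\ep^2.
\]
A combination $\Psi$ of $\Psi_1$ and $\psi^\ep$, with positive coefficients independent of $\ep$, then satisfies $1\le\Psi\le C$ and $-\cM\Psi\ge\ep^2+e^{-\al z}$. By monotonicity, $|u|\le\Psi$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{cons}]
If $d(x)\ge\delta/2$, then $|\ol B|+|\varrho^\ep|\le Ce^{-\al z}\le C\ep^3$. We therefore fix $x\in\Om$ with $d(x)<\delta/2$. Then $\chi(x)=1$ and $Dd(x)=-\nu(\hat x)$. We write $\tilde g=g-g_\infty$ and
\[
z_0(\xi)=z+\xi\cdot Dd(x),\qquad z_1(\xi)=\ep^{-1}d(x+\ep\xi).
\]
Both functions are at least $z-|\xi|$. For $j=0,1$ let
\[
I_j=\int\varrho(x,z_j(\xi))\,p\,d\xi+\int\1_{\{z_j(\xi)\le0\}}\,\tilde g\Big(\hat x,\frac\xi{|\xi|}\Big)\,p\,d\xi.
\]
Equation \eqref{milne} says that $I_0=\varrho^\ep(x)$. We show that $|\ol B(x)-I_1|$ and $|I_1-I_0|$ are both at most $C\ep e^{-\al z}$.
\smallskip

Let $A$ be the set of $\xi$ such that the segment $[x,x+\ep\xi]$ lies in $\Om$. For $\xi\notin A$, let $x_\xi$ be the first point of this segment on $\pl\Om$. In polar coordinates the definition of $B$ reads
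\[
\ol B(x)=\int_A\varrho(x+\ep\xi,z_1(\xi))\,p\,d\xi+\int_{\R^n\setminus A}\tilde g\Big(x_\xi,\frac\xi{|\xi|}\Big)\,p\,d\xi.
\]
If $\xi\notin A$, then $|\xi|\ge z$ and $|x_\xi-\hat x|\le2\ep|\xi|$. Hence, by Proposition~\ref{half2}, replacing $x+\ep\xi$ by $x$ and $x_\xi$ by $\hat x$ changes each integrand by at most $C\ep|\xi|e^{-\al(z-|\xi|)}p$. The integral of this error is at most $C\ep e^{-\al z}$.

After this replacement, the only difference from $I_1$ comes from the set $A'=\{z_1>0\}\setminus A$ of flights that leave $\Om$ and come back. For $\xi\in A'$ the function $r\mapsto d(x+\ep r\xi)$ has an interior minimum on $[0,1]$, where its derivative vanishes. Therefore
\[
|\xi\cdot Dd(x)|\le C\ep|\xi|^2\quad\text{and}\quad|\xi|\ge z.
\]
The set $\{v\in\Sp:|v\cdot Dd(x)|\le h\}$ has measure at most $Ch$, and so
\[
\int_{A'}p\,d\xi\le C\ep\int_z^\infty re^{-r}\,dr\le C\ep e^{-\al z}.
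\]
Since $\varrho$ and $\tilde g$ are bounded, we obtain $|\ol B(x)-I_1|\le C\ep e^{-\al z}$.
\smallskip

Both integrals in $I_j$ have the form $\int\varphi(z_j)\,q\,d\xi$, where $\varphi$ is a Borel function, $q\in C^1(\R^n\setminus\{0\})$ and
\[
|\varphi(r)|\le Ce^{-\al r}\ \text{ for }\ r\in\R,\qquad |q|\le Cp,\qquad|Dq|\le C(1+|\xi|^{-1})p.
\]
Let $h=z_1-z_0$ and $z_\vartheta=z_0+\vartheta h$ for $\vartheta\in[0,1]$. Then $z_\vartheta\ge z-|\xi|$, and Taylor's formula gives
\[
|h|\le C\ep|\xi|^2,\qquad|Dh|\le C\ep|\xi|,\qquad|D^2h|\le C\ep.
\]
Write $\pl=Dd(x)\cdot D_\xi$. There is $c>0$ such that $\pl z_\vartheta=1+\vartheta\,\pl h\ge1/2$ for $|\xi|\le2c/\ep$. Take a smooth $\gamma(\xi)\in[0,1]$ which equals $1$ for $|\xi|\le c/\ep$, vanishes for $|\xi|\ge2c/\ep$ and satisfies $|D\gamma|\le C\ep$. Then
\[
\int|\varphi(z_j)\,q|\,(1-\gamma)\,d\xi\le Ce^{-\al z}\int_{c/\ep}^\infty e^{-(1-\al)r}\,dr\le C\ep e^{-\al z}.
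\]

Suppose first that $\varphi$ is smooth. Since $hq\gamma\in W^{1,1}(\R^n)$, we may integrate by parts:
\[
\frac d{d\vartheta}\int\varphi(z_\vartheta)\,q\gamma\,d\xi
=\int\pl\big(\varphi(z_\vartheta)\big)\frac{hq\gamma}{\pl z_\vartheta}\,d\xi
=-\int\varphi(z_\vartheta)\,\pl\Big(\frac{hq\gamma}{\pl z_\vartheta}\Big)\,d\xi.
\]
The last factor is bounded by $C\ep(|\xi|+|\xi|^2)p$, and $|\varphi(z_\vartheta)|\le Ce^{-\al(z-|\xi|)}$. Integrating in $\vartheta$, we get
\[
\Big|\int\big(\varphi(z_1)-\varphi(z_0)\big)\,q\gamma\,d\xi\Big|\le C\ep e^{-\al z}.
\]
This bound involves no derivative of $\varphi$. Because $\pl z_j\ge1/2$ on the support of $\gamma$, the images of $|q|\gamma\,d\xi$ under $z_0$ and $z_1$ are absolutely continuous. The bound thus extends to Borel $\varphi$ by mollification, and $|I_1-I_0|\le C\ep e^{-\al z}$.
\end{proof}

\section{The half-space problems}

The generator of $(Z,R)$ is $\cK=\pl_{ww}-w\pl_w+w\pl_z$, and
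\[
S_t:=Z_t+R_t=z+w+\sqrt2\,W_t.
\]
Along the integers, $R_k=O(\sqrt{\log k})$ and $\liminf S_k/\sqrt k=-\infty$ almost surely. Hence $T<\infty$. If $z>0$, then $S_T=R_T\le0$. With $T_c=\inf\{t\ge0:S_t\le c\}$ we therefore have
\begin{equation}\label{T}
T\ge T_0,\qquad\E e^{-T_c}=e^{-(z+w-c)}\ \text{ if }\ z+w\ge c,\qquad\E e^{-T}\le e^{-z-w}.
\end{equation}

\begin{lem}\label{mom}
Let $z>0$.

\emph{(i)} For $\theta\in(0,1/2)$ there is $C>0$ such that $\E e^{\theta R_T^2}\le Ce^{\theta w^2+|w|}$.

\emph{(ii)} There is $C>0$ such that $\E|R_{T_c}|\le C(1+|w|)$ whenever $z+w\ge c$.
\end{lem}

\begin{proof}
We have $\cK e^{-z-w}=e^{-z-w}$ and
\[
\cK e^{\theta w^2-z-w}=\big((2\theta w-1)^2+2\theta-2\theta w^2\big)e^{\theta w^2-z-w}.
\]
The last bracket is negative for large $|w|$. Hence, for some $K>0$, the function $\Phi=(e^{\theta w^2}-K)e^{-z-w}$ satisfies $\cK\Phi\le0$. It is bounded below on $\{z\ge0\}$ and on $\{z+w\ge c\}$, so we may stop it at $T$ and at $T_c$. The first choice gives (i), because $\Phi(0,r)\ge\frac12e^{\theta r^2}-C$ for $r\le0$. The second gives $\E\exp(\theta R_{T_c}^2)\le e^{\theta w^2}+K$, and (ii) follows from Jensen's inequality.
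\end{proof}

\begin{proof}[Proof of Proposition~\ref{half1}]
Let $\varphi$ be a Borel function with $|\varphi|\le1$. Set $F(z,w)=\E\varphi(R_T)$ for $z>0$, and $F=0$ for $z\le0$. The law of $(Z_1,R_1)$ is Gaussian, with a fixed nondegenerate covariance and a mean that is linear in $(z,w)$. Thus $F_1(z,w):=\E F(Z_1,R_1)$ is Lipschitz with a universal constant. If $z>0$ and $z+w>0$, the Markov property and \eqref{T} give
\[
|F-F_1|\le2\,\mathbb P(T_0\le1)\le4e^{-(z+w)^2/4}.
\]

Take two points with $z,z'>0$ and $z+w=z'+w'=c\ge2$, and drive both processes with the same Brownian motion. They have the same $S$, and neither is absorbed before $T_{c/2}$. At that time their distance is $\sqrt2\,e^{-T_{c/2}}|w-w'|$. The strong Markov property, the estimates above and \eqref{T} yield
\[
|F(z,w)-F(z',w')|\le C|w-w'|e^{-c/2}+Ce^{-c^2/16}\le C(1+|w-w'|)e^{-c/2}.
\]
If only $z+w\ge c\ge2$, we first run the process until $T_c$ and use Lemma~\ref{mom}(ii). This gives
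\[
|F(z,w)-F(c,0)|\le C(1+|w|)e^{-c/2}.
\]
These bounds are uniform in $\varphi$. Hence the laws $P_{z,w}$ of $R_T$ converge in total variation to a probability measure $\pi$, and
\begin{equation}\label{TV}
\|P_{z,w}-\pi\|_{\rm TV}\le C(1+|w|)e^{-(z+w)/2}.
\end{equation}
For $z+w<2$ the inequality is trivial. By Lemma~\ref{mom}(i), $\pi$ has all moments, and the moments of $P_{z,w}$ are bounded by weights in $|w|$, uniformly in $z$. This proves (i).
\smallskip

We turn to (iii). If $|\varphi(r)|\le(1+|r|)^k$, then \eqref{TV} and the Cauchy--Schwarz inequality give
\begin{equation}\label{wTV}
\Big|\E\varphi(R_T)-\int\varphi\,d\pi\Big|
\le C\|P_{z,w}-\pi\|_{\rm TV}^{1/2}\Big(\int\varphi^2\,d(P_{z,w}+\pi)\Big)^{1/2}\le\om(|w|)e^{-z/4}.
\end{equation}
By \eqref{A3}, for some $k$ and all $t\ge0$,
\[
\big|\E\,G(x,r,e^{-t}\eta+\sqrt{1-e^{-2t}}\,\xi)-\E\,G(x,r,\xi)\big|\le Ce^{-t}(1+|r|+|\eta|)^k.
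\]
Moreover, \eqref{T} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eT}
\E\big[e^{-T}(1+|R_T|+|\eta|)^k\big]\le\om(|w|+|\eta|)e^{-z/2}.
\end{equation}
Together with \eqref{wTV}, applied to $\varphi(r)=\E\,G(x,r,\xi)$, these bound $U-g_\infty$.

The law of $(T,R_T,\xi)$ does not depend on $x$ or $\eta$, so we may differentiate in these variables under the expectation. Thus $g_\infty$ is smooth, and the same argument with $D_xG$ in place of $G$ bounds $D_x(U-g_\infty)$. Finally, $D_\eta U=\E[e^{-T}D_\eta G]$ is bounded by \eqref{eT}.
\smallskip

It remains to prove (ii). Since $G$ is invariant under translations of $\eta$ along $e$, so is $U$. For fixed $x$, \eqref{U} is the expected boundary value for the Markov process formed by $(Z,R)$ and an independent Ornstein--Uhlenbeck process with generator $\Delta_\eta-\eta\cdot D_\eta$. Extend $U$ by zero to $z\le0$. In $\{z>0\}$ it is the locally uniform limit, as $t\to0$, of its averages against the Gaussian transition kernels at time $t$, and hence it is continuous there. By the Markov property it solves the first equation in \eqref{Ueq} in the sense of distributions. This equation is hypoelliptic by H\"ormander's theorem \cite{H}, and its coefficients do not depend on $x$. The $x$-derivatives of $U$ are locally bounded solutions to the same equation, so the interior estimates give smoothness in all variables.

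For the continuity at the boundary we write $Z_t=z+w(1-e^{-t})+Z^0_t$, where $Z^0$ starts from $(0,0)$. By symmetry and Blumenthal's zero-one law, $Z^0$ almost surely takes negative values at arbitrarily small times. Hence, if $(z,w)\to(0,w_0)$ with $w_0\le0$, then $T\to0$ and $R_T\to w_0$ almost surely. Lemma~\ref{mom}(i) allows us to pass to the limit in \eqref{U}.
\end{proof}

For the last proof we use a theorem of Stone \cite{St}; see also \cite[Section~VII.2]{A}. Let $H>0$ be a random variable with a density and a finite exponential moment, and let $\mathsf U$ be its renewal measure. Then, for some $\al>0$,
\begin{equation}\label{stone}
\int_{[0,\infty)}e^{\al r}\,\Big|\mathsf U(dr)-\frac{dr}{\E H}\Big|<\infty.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{half2}]
Fix $x\in\pl\Om$, and let $\xi_1,\xi_2,\dots$ be independent with density $p$. The walk $z-(\xi_1+\dots+\xi_k)\cdot\nu$ is symmetric and therefore reaches $(-\infty,0]$. It follows that the only bounded solution to \eqref{milne} is the expectation of $g(x,\cdot)$ at the direction of the step at which this first happens.

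Let $H$ be the amount by which the walk first falls below its starting point, and let $V$ be the direction of that step. The length of a step is exponential. Hence, given $V$, the variable $H$ is exponential with mean $V\cdot\nu\in(0,1]$. In particular $H$ has a density and $\mathbb P(H\ge r)\le e^{-r}$. The Markov property gives the renewal equation
\[
\rho(x,z)=\E[\rho(x,z-H);\,H<z]+h(z),\qquad h(z):=\E[g(x,V);\,H\ge z],
\]
with $|h(z)|\le e^{-z}\sup|g|$. Thus $\rho(x,\cdot)=\mathsf U*h$. By \eqref{stone}, in which we may take $\al\le1/4$,
\[
|\rho(x,z)-g_\infty(x)|\le Ce^{-\al z}\sup|g|,\quad\text{where}\quad g_\infty(x)=\frac{\E[H\,g(x,V)]}{\E H}.
\]

Locally on $\pl\Om$ we choose smooth orthogonal matrices $O(x)$ that map a fixed unit vector to $\nu(x)$. The problem then has a fixed normal and the datum $g(x,O(x)\,\cdot)$. Differentiating under the expectation, we see that $g_\infty$ is smooth and that $D_x(\rho-g_\infty)$ satisfies the same kind of estimate.

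Finally, the law of $(H,V)$ is invariant under the orthogonal maps that fix $\nu$. Hence $\E[HV]=\ell_n\,\E H\,\nu$, with $\ell_n=\E[H\,V\cdot\nu]/\E H>0$, which is the last claim.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A} S.~Asmussen, \emph{Applied Probability and Queues}, 2nd ed., Springer, New York, 2003.

\bibitem{BSS} C.~Bardos, R.~Santos and R.~Sentis, Diffusion approximation and computation of the critical size, \emph{Trans. Amer. Math. Soc.} 284 (1984), 617--649.

\bibitem{BP} R.~Beals and V.~Protopopescu, Half-range completeness for the Fokker--Planck equation, \emph{J. Stat. Phys.} 32 (1983), 565--584.

\bibitem{BLP} A.~Bensoussan, J.-L.~Lions and G.~C.~Papanicolaou, Boundary layers and homogenization of transport processes, \emph{Publ. Res. Inst. Math. Sci.} 15 (1979), 53--157.

\bibitem{DV} E.~Dematt\`e and J.~J.~L.~Vel\'azquez, On the diffusion approximation of the stationary radiative transfer equation with absorption and emission, preprint, 2023.

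\bibitem{E} L.~C.~Evans, The perturbed test function method for viscosity solutions of nonlinear PDE, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 111 (1989), 359--375.

\bibitem{FH} M.~Freidlin and W.~Hu, Smoluchowski--Kramers approximation in the case of variable friction, \emph{J. Math. Sci.} 179 (2011), 184--207.

\bibitem{GM} E.~Gobet and S.~Menozzi, Stopped diffusion processes: boundary corrections and overshoot, \emph{Stochastic Process. Appl.} 120 (2010), 130--162.

\bibitem{GW} Y.~Guo and L.~Wu, $L^2$ diffusive expansion for neutron transport equation, preprint, 2023.

\bibitem{HDL} P.~S.~Hagan, C.~R.~Doering and C.~D.~Levermore, Mean exit times for particles driven by weakly colored noise, \emph{SIAM J. Appl. Math.} 49 (1989), 1480--1513.

\bibitem{H} L.~H\"ormander, Hypoelliptic second order differential equations, \emph{Acta Math.} 119 (1967), 147--171.

\bibitem{HMVW} S.~Hottovy, A.~McDaniel, G.~Volpe and J.~Wehr, The Smoluchowski--Kramers limit of stochastic differential equations with arbitrary state-dependent friction, \emph{Comm. Math. Phys.} 336 (2015), 1259--1283.

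\bibitem{HJV} H.~J.~Hwang, J.~Jang and J.~J.~L.~Vel\'azquez, The Fokker--Planck equation with absorbing boundary conditions, \emph{Arch. Ration. Mech. Anal.} 214 (2014), 183--233.

\bibitem{IST} H.~Ishii, P.~E.~Souganidis and H.~V.~Tran, On the Langevin equation with variable friction, arXiv:1705.05478.

\bibitem{LRR} T.~Leli\`evre, M.~Ramil and J.~Reygner, A probabilistic study of the kinetic Fokker--Planck equation in cylindrical domains, \emph{J. Evol. Equ.} 22 (2022).

\bibitem{MW} T.~W.~Marshall and E.~J.~Watson, A drop of ink falls from my pen\dots\ It comes to earth, I know not when, \emph{J. Phys. A} 18 (1985), 3531--3559.

\bibitem{R} M.~Ramil, Quasi-stationary distribution for the Langevin process in cylindrical domains, part II: overdamped limit, \emph{Electron. J. Probab.} 27 (2022).

\bibitem{S} D.~Siegmund, Corrected diffusion approximations in certain random walk problems, \emph{Adv. Appl. Probab.} 11 (1979), 701--719.

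\bibitem{St} C.~Stone, On moment generating functions and renewal theory, \emph{Ann. Math. Statist.} 36 (1965), 1298--1301.

\bibitem{WU} M.~C.~Wang and G.~E.~Uhlenbeck, On the theory of the Brownian motion II, \emph{Rev. Modern Phys.} 17 (1945), 323--342.

\bibitem{W1} L.~Wu, Boundary layer of transport equation with in-flow boundary, \emph{Arch. Ration. Mech. Anal.} 235 (2020), 2085--2169.

\bibitem{W2} L.~Wu, Diffusive limit of transport equation in 3D convex domains, \emph{Peking Math. J.} 4 (2021), 203--284.

\bibitem{WG} L.~Wu and Y.~Guo, Geometric correction for diffusive expansion of steady neutron transport equation, \emph{Comm. Math. Phys.} 336 (2015), 1473--1553.

\bibitem{WYG} L.~Wu, X.~Yang and Y.~Guo, Asymptotic analysis of transport equation in annulus, \emph{J. Stat. Phys.} 165 (2016), 585--644.

\end{thebibliography}

\end{document}
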